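\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,latexsym,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{question}{Question}[section]

\newenvironment{proof}
      {\medskip\noindent{\bf Proof:}\hspace{1mm}}
      {\hfill$\Box$\medskip}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\dg}{^\circ}

\title{\vspace{-0.7cm}Two forbidden distances that need exactly seven colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\chi(\{1,d\})$ be the least number of colors in a coloring of the plane with no monochromatic pair at distance $1$ or $d$. We prove that $\chi(\{1,d\})=7$ for all $d$ in an open interval around $2\sin 40\dg$. Nothing is assumed about the color classes, and the proof uses no computer. This appears to be the first exact value of the chromatic number of the plane with one or two forbidden distances. For the same $d$, it follows that every red/blue-coloring with no red pair at distance $1$ or $d$ contains a blue translate of every six-point set, and six is best possible.
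\end{abstract}

\section{Introduction}

Write $\mathbb{E}^2$ for the Euclidean plane. For a set $D$ of positive reals, let $\chi(D)$ be the least number of colors in a coloring of $\mathbb{E}^2$ where no two points of the same color have their distance in $D$. We are interested in the following question.

\begin{question}
Given $d \geq 1$, what is $\chi(\{1,d\})$?
\end{question}

The case $d=1$ is the Hadwiger--Nelson problem. De Grey~\cite{dG} showed that $\chi(\{1\}) \geq 5$, and a recent paper of OpenAI~\cite{OAI} shows that $\chi(\{1\}) \geq 6$. Before that, the bound $\chi(\{1,d\}) \geq 6$ had been proved for a few special $d$ by Huddleston~\cite{Hud}, by Exoo and Ismailescu~\cite{EI} and by De Neve et al.~\cite{DN}. In the other direction, consider the usual $7$-coloring by regular hexagons of diameter $\delta<1$. Distinct hexagons of one color are at distance at least $\delta\sqrt{7}/2$, so $\chi(\{1,d\}) \leq 7$ for $d<\sqrt{7}/2 = 1.322\ldots$. As far as we know, $\chi(\{1,d\})$ has not been determined for any $d$.

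More is known when a whole interval of distances is forbidden. Extending work of Exoo~\cite{Ex}, Chybowska-Sok\'o\l, Junosza-Szaniawski and W\c{e}sek~\cite{CJW} showed that $\chi([1,d]) \geq 7$ for $d > 2\sin 40\dg = 1.285\ldots$. Parts~\cite{Pa} found a short proof, and Voronov~\cite{Vo} extended the bound to all $d>1$. These arguments use the fact that a set avoiding an interval of distances may be thickened slightly. A set avoiding two distances has no such slack. Our main result is that two distances can nevertheless be enough.

\begin{theorem} \label{thm:main}
There exists $\varepsilon>0$ such that $\chi(\{1,d\})=7$ whenever $|d-2\sin 40\dg|<\varepsilon$.
\end{theorem}

No bound on the density of a single color class can prove this. Indeed, open discs of diameter $1$ centered on a triangular lattice of side $1+d$ avoid both distances, and their density exceeds $0.17>1/6$.

Theorem~\ref{thm:main} has a consequence for the red/blue problems of Erd\H{o}s et al.~\cite{EGMRSS} and of Conlon and Fox~\cite{CF}, by an argument of Szlam~\cite{Sz}. Suppose that no two red points are at distance $1$ or $d$ and that $K=\{k_1,\dots,k_t\}$ has no blue translate. Give each point $p$ the least $i$ for which $p+k_i$ is red. This coloring avoids both distances, so $t \geq \chi(\{1,d\})$. Conversely, the seven classes of the hexagonal coloring are translates $X-k_1,\dots,X-k_7$ of one set $X$. If $X$ is red and the rest is blue, then $\{k_1,\dots,k_7\}$ has no blue translate. We therefore have the following.

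\begin{theorem} \label{thm:ramsey}
For all $d$ sufficiently close to $2\sin 40\dg$, every red/blue-coloring of $\mathbb{E}^2$ with no red pair at distance $1$ or $d$ contains a blue translate of every six-point set. This fails for some seven-point set.
\end{theorem}

We deduce Theorem~\ref{thm:main} from a topological statement. Say that a set {\it crosses} a circle if it has a point strictly inside and a point strictly outside. A closed set $S$ is {\it $d$-admissible} if no connected subset of $S$ crosses a circle of radius $1$ or $d$ centered at a point of $S$. Such a set may well contain the forbidden distances, as a closed disc of diameter $1$ does.

\begin{theorem} \label{thm:closed}
If $d=2\sin 40\dg$, then $\mathbb{E}^2$ is not the union of six $d$-admissible sets.
\end{theorem}

The one substantial result that we quote is the rigidity theorem of~\cite{OAI}, and our passage to measurable colorings follows that paper. The study of the circle around a point where several colors meet goes back to Woodall~\cite{Wo} and Townsend~\cite{To}. Boundaries between two colors are used to exclude both of them by Sokolov and Voronov~\cite{SV}, and cycles of such boundaries through a point appear in~\cite{OAI}. The $18$-vertex graph in Lemma~\ref{lem:three} is the one used by Parts~\cite{Pa}. Most of our work goes into two situations that the seven-color theorem for maps in~\cite{SV} excludes by hypothesis. Boundaries may run along circles of a forbidden radius, and the points where three or more colors meet may accumulate.

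\section{Proof of Theorem~\ref{thm:main}}

In this section, we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:closed}. Identify $\mathbb{E}^2$ with $\mathbb{C}$. A {\it character} of a countable field $L \subset \mathbb{C}$ is a homomorphism from its additive group to the unit circle. The characters form a compact group, in which those that are continuous for the usual topology on $L$ form a Borel set. The following is~\cite[Theorem 2.3]{OAI}.

\begin{theorem} \label{thm:rigid}
Suppose that a Borel probability measure on the characters of $\Qb$ is invariant under the rotations given by algebraic numbers of modulus one, and gives measure zero to the continuous characters. Then it is Haar measure.
\end{theorem}

To allow transcendental $d$, we extend this to larger fields. Let $L \subset \mathbb{C}$ be a countable, algebraically closed field that is closed under conjugation, and let $U=\{u \in L : |u|=1\}$. Every element of $L$ of modulus at most $2$ is a sum of two elements of $U$.

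\begin{lemma} \label{lem:rigid}
Let $\eta$ be a random character of $L$ whose law is invariant under $U$ and which is almost surely discontinuous. Then $\eta(a)$ has mean zero for every nonzero $a \in L$.
\end{lemma}

\begin{proof}
Let $V$ be the set of $a \in L$ for which $e \mapsto \eta(ae)$ is continuous on $\Qb$. This is a random $\Qb$-subspace of $L$ with a $U$-invariant law. We first show that almost surely $V=\{0\}$ or $V=L$.

Fix a transcendental $w \in U$. There is a real transcendental $\lambda \in L$ such that $w=b_1^2$, where $b_s=(\lambda+is)/(\lambda-is) \in U$ for positive integers $s$. One checks that
\begin{equation} \label{eq:blaschke}
\frac{s-t}{s+t}\,(b_sb_t-1)=b_s-b_t.
\end{equation}
For $a \in L$, let $G_n(a)$ be the bipartite graph of pairs $n<t \leq 2n<s \leq 3n$ with $ab_sb_t \in V$. The mixed derivative of $(s-t)/(s+t)$ is positive for $s>t$. Hence, if $G_n(a)$ has a $4$-cycle, the alternating sum of~\eqref{eq:blaschke} around it shows that $a \in V$. So $G_n(a)$ has density $O(n^{-1/2})$ when $a \notin V$. But its expected density is the probability that $a \in V$. On the event $a \in V$, the density therefore tends to $1$ in probability. Along a subsequence of $n$, it does so almost surely for all $a$.

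Suppose that $a \in V$. By Poincar\'e recurrence, almost surely $aw^k \in V$ for some $k \geq 1$. Choose a set $I$ of $2k+1$ values of $t$ with a common neighbor in $G_n(a) \cap G_n(aw^k)$. The differences $b_t-b_{t'}$ with $t,t' \in I$ span the space $\mathcal{R}$ of functions $\lambda P(\lambda)/\prod_{t \in I}(\lambda-it)$, where $P$ is a polynomial over $\Qb$ of degree less than $2k$. By~\eqref{eq:blaschke}, both $a\mathcal{R}$ and $aw^k\mathcal{R}$ lie in $V$. We can choose $f \in \mathcal{R}$ agreeing with $w^{1-k}$ to order $2k$ at $\lambda=i$. Then $g=w-fw^k-1$ has no pole at $i$ and vanishes at $0$ and $\infty$, so $g \in \mathcal{R}$. Thus $aw=a+ag+aw^kf \in V$. It follows that almost surely $UV=V$, and so $V$ is $\{0\}$ or $L$.

Suppose that $V=L$ with positive probability, and condition on this event. There is a $\Qb$-linear map $\xi : L \to \mathbb{C}$ with $\eta(ae)=\exp(i\,\mathrm{Re}(\xi(a)e))$ for all $a \in L$ and $e \in \Qb$. The law of $\xi(u)$ is the same for all $u \in U$, so $\xi$ is bounded in probability on the unit disc of $L$. By scaling, it is continuous in probability. Approximating $a$ by algebraic numbers gives $\xi(a)=a\xi(1)$ almost surely. But then $\eta$ is continuous, a contradiction. Hence $V=\{0\}$ almost surely, and Theorem~\ref{thm:rigid} applies to $e \mapsto \eta(ae)$ for each $a \neq 0$.
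\end{proof}

Let $\rho_d$ be the sum of the uniform probability measures on the circles of radius $1$ and $d$ about the origin. A {\it weak coloring for $d$} consists of measurable functions $f_1,\dots,f_6 : \mathbb{E}^2 \to [0,1]$ such that, almost everywhere, $\sum_i f_i=1$ and $f_i \cdot (f_i * \rho_d)=0$ for each $i$. The next proof is the transfer argument of~\cite{OAI}.

\begin{lemma} \label{lem:transfer}
If $\chi(\{1,d\}) \leq 6$, then there is a weak coloring for $d$.
\end{lemma}

\begin{proof}
Take $L$ containing $d$. The group $L \rtimes U$ is solvable, hence amenable, so it preserves a probability measure $\mu$ on the compact space of $6$-colorings of $L$ that avoid both distances. Let $T_a$ denote translation by $a$ on $L^2(\mu)$, and let $h_i$ be the indicator that the origin has color $i$. The functions $h$ with $\|T_ah-h\| \to 0$ as $a \to 0$ form a closed invariant sublattice containing the constants. The projection $P$ onto it is therefore a conditional expectation that commutes with the group. In particular, the $Ph_i$ are nonnegative and have sum $1$.

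Any function whose spectral measure is carried by the continuous characters is in the range of $P$. So the spectral measure of $h_i-Ph_i$ gives these characters measure zero, and it is $U$-invariant. By Lemma~\ref{lem:rigid},
$$\langle T_aPh_i,Ph_i \rangle=\langle T_ah_i,h_i \rangle=0$$
for all $a \in L$ of modulus $1$ or $d$. The map $a \mapsto T_aPh_i$ extends continuously to $\mathbb{C}$, and the left-hand side remains zero on the two circles. Take jointly measurable versions $f_i(a,\omega)$ of these maps. By Fubini's theorem, they form a weak coloring for almost every $\omega$.
\end{proof}

\begin{lemma} \label{lem:limit}
If $d_n \to d>1$ and there is a weak coloring for each $d_n$, then there is one for $d$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which the functions $f_{i,n}$ have weak-$*$ limits $f_i$. Their restrictions to any fixed disc are bounded in $L^2$, and the Fourier transforms of these restrictions converge locally uniformly. The Fourier transforms of the $\rho_{d_n}$ converge and tend to zero at infinity, uniformly in $n$. By Plancherel's theorem, $f_{i,n}*\rho_{d_n} \to f_i*\rho_d$ locally in $L^2$. So the defining equations pass to the limit.
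\end{proof}

\begin{lemma} \label{lem:cover}
If there is a weak coloring for $d>1$, then $\mathbb{E}^2$ is the union of six $d$-admissible sets.
\end{lemma}

\begin{proof}
Write $\rho=\rho_d$ and call a Borel set $X$ {\it independent} if $1_X*\rho=0$ almost everywhere on $X$. Increasing unions of independent sets are independent. So we may enlarge each set $\{f_i>0\}$ to an independent set $X_i$ that is maximal up to null sets. Put $g_i=1_{X_i}*\rho$. Then $X_i=\{g_i=0\}$ up to a null set, since any part of $\{g_i=0\}$ of diameter less than $1$ can be added to $X_i$.

For $i=1,\dots,6$ in turn, let
$$O_i=\{x : g_j(x)>0 \text{ for all } j>i\} \setminus (F_1 \cup \dots \cup F_{i-1}),$$
and let $F_i$ be the closed set of points whose neighborhoods all meet $O_i$ in positive measure. Since $O_6$ is open, the $F_i$ cover the plane. We claim that $g_i=0$ almost everywhere on $O_i$. For $i=1$, this holds because the $X_j$ cover almost every point. For $i>1$, a point of $O_i$ where $g_i>0$ lies in the null set $O_{i-1} \setminus F_{i-1}$. Thus almost all of $O_i$ lies in $X_i$, and $O_i$ is independent.

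The measure $\rho*\rho$ is absolutely continuous, so
$$\int |g_j(y+u)-g_j(y'+u)|\,d\rho(u) \leq \int |1_{X_j}(y+v)-1_{X_j}(y'+v)|\,d(\rho*\rho)(v) \to 0$$
as $y' \to y$. Let $h$ be the product of the $g_j$ with $j>i$ and a bounded, continuous, nonnegative function that vanishes exactly on $F_1 \cup \dots \cup F_{i-1}$. The display shows that $h*\rho$ is continuous. Since $O_i=\{h>0\}$, the set where $1_{O_i}*\rho>0$ is open. It meets $O_i$ in a null set, so it misses $F_i$.

Now let $Q$ be an open disc in $F_i$. Then $\int_{O_i} 1_Q*\rho=\int_Q 1_{O_i}*\rho=0$, so the open set where $1_Q*\rho>0$ misses $F_i$. That is, no interior point of $F_i$ is at distance $1$ or $d$ from a point of $F_i$. Let $S_i$ be the closure of the interior of $F_i$. These sets still cover the plane, since the boundaries of the $F_i$ are nowhere dense. Suppose that a connected subset of $S_i$ crosses a circle of radius $1$ or $d$ centered in $S_i$. Then it also crosses, and therefore meets, such a circle centered in the interior of $F_i$. This is impossible, so $S_i$ is $d$-admissible.
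\end{proof}

By Theorem~\ref{thm:closed} and Lemma~\ref{lem:cover}, there is no weak coloring for $2\sin 40\dg$. By Lemma~\ref{lem:limit}, there is none for any nearby $d$. Lemma~\ref{lem:transfer} and the hexagonal coloring now give Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:closed}}

Let $d=2\sin 40\dg$ and suppose that the $d$-admissible sets $S_1,\dots,S_6$ cover the plane. A point {\it has color $i$} if it lies in $S_i$, so a point may have several colors. Every point has a neighborhood in which only its own colors occur. Let $Z$ be the closed set of points with at least three colors. We will find points of $Z$, called vertices, where the colors meet in a topologically essential way. We then show that a vertex cannot have three, four, five or six colors.

Throughout, $r$ is $1$ or $d$, and $C_r(x)$ is the circle of radius $r$ about $x$. The words {\it inside} and {\it outside} are meant strictly. Arcs have positive length, and a {\it continuum} is a compact connected set with more than one point. Recall that a continuum has arbitrarily small subcontinua through each of its points.

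\subsection{Rings}

The {\it ring} of $x$ is $R(x)=C_1(x) \cup C_d(x)$. We describe its points by their angles about $x$, and {\it before} and {\it after} refer to increasing angle. Two points of the ring are {\it neighbors} if they are at distance $1$ or $d$. The angles between neighbors are as follows, where $\alpha=\arccos(1/2d) \approx 67.1\dg$ and $\beta=180\dg-2\alpha \approx 45.8\dg$.
\begin{center}
\begin{tabular}{c|ccc}
 & both inner & one inner, one outer & both outer \\ \hline
distance $1$ & $60\dg$ & $50\dg$ & $\beta$ \\
distance $d$ & $80\dg$ & $\alpha$ & $60\dg$
\end{tabular}
\end{center}
So each point $y$ of the ring has eight neighbors, at eight different angles, and $R(y)$ meets $R(x)$ transversally at each of them. The algebraic integer $d^2=2-2\cos 80\dg$ has norm $3$. Hence $2\cos\alpha=1/d$ is not an algebraic integer, and $\alpha$ and $\beta$ are irrational multiples of $360\dg$.

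A {\it heptagon} is a closed walk in the ring made of six steps of $50\dg$ followed by one of $60\dg$. Let $\Sigma$ be the map that interchanges the two circles and adds $\alpha$ to each angle. It moves every point to a neighbor and preserves steps of $50\dg$ and $60\dg$.

An {\it $ij$-edge at $x$} is a continuum in $S_i \cap S_j$ containing $x$. A {\it direction} of such an edge is a limit of vectors $(z-x)/|z-x|$ as $z \to x$ in the edge. If $v$ is a direction and $|q-x|=r$, then the edge has a point inside $C_r(q)$ when $\langle v,q-x \rangle>0$, and a point outside when $\langle v,q-x \rangle<0$.

\begin{lemma} \label{lem:edge}
(a) Let $|q-x|=r$. If an $ij$-edge at $x$ has a point inside $C_r(q)$, then the points near $q$ and outside $C_r(x)$ have neither color $i$ nor color $j$. The same holds with inside and outside interchanged.

(b) If every neighborhood of $x$ contains a continuum in $\bigcap_{i \in I} S_i$, then every point of $R(x)$ has a color not in $I$.
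\end{lemma}

\begin{proof}
In (a), the edge crosses the circle of radius $r$ about each of the points in question. In (b), take distinct points $a,b$ of such a continuum. A point inside one of $C_r(a),C_r(b)$ and outside the other has no color from $I$, and these points accumulate at every point of $C_r(a)$. Now let $a \to x$ and use that the remaining $S_j$ are closed.
\end{proof}

Suppose that a ring, or an arc or circle in it, is covered by finitely many closed sets $L_0,L_1,\dots$, each contained in some $S_i$. Give a point the {\it label} $a$ if it is interior to an arc of the ring in $L_a$ and lies in no $L_b$ with $b<a$. The labels are locally constant and are defined on a dense open set. By admissibility, neighbors never have the same label. By the Baire category theorem, any countable set of points can be rotated about $x$ by an arbitrarily small angle so as to avoid the unlabeled points.

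\begin{lemma} \label{lem:two}
Two of the sets $S_i$ cannot cover $C_d(x)$, nor an arc of $C_1(x)$ longer than $120\dg$.
\end{lemma}

\begin{proof}
On $C_d(x)$, the label would be constant on a fully labeled orbit of the rotation by $2\beta$. Such orbits are dense, so there would be only one label, which is absurd. On $C_1(x)$, the angles $0\dg,80\dg,20\dg,100\dg,40\dg,120\dg,60\dg$ form an odd cycle of neighbors.
\end{proof}

Three sets can cover a ring, but the next lemma says that they cannot cover much more. This is the reason for our choice of $d$. Given unit vectors $v_1,v_2,v_3$, not necessarily distinct, call a unit vector $u$ {\it regular} if it is orthogonal to none of them. A regular $u$ is {\it outward} if at least two of the numbers $\langle u,v_k \rangle$ are positive, and {\it inward} otherwise.

\begin{lemma} \label{lem:three}
Let $L_0,L_1,L_2$ be closed sets, each contained in some $S_i$, whose union $L$ contains $R(x)$. Then there are no $v_1,v_2,v_3$ with the following property: for every regular $u$, some arc of $C_1(x)$ with midpoint $x+u$ is a limit of circular arcs in $L$ that lie outside $C_1(x)$ if $u$ is outward and inside $C_1(x)$ if $u$ is inward.
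\end{lemma}

\begin{proof}
Call an angle $\psi$ {\it generic} if all points of the ring with angles in $\psi+10\dg\mathbb{Z}+\alpha\mathbb{Z}$ are labeled. Regard the labels as residues modulo $3$, and give each step between neighbors the sign $\pm 1$ that is congruent to the change in label. The {\it weight} of a closed walk is the sum of its signs. It is divisible by $3$ and has the parity of the length, so closed walks of length four have weight zero. Hence two closed walks have equal weight if their corresponding points are neighbors.

For generic $\psi$, let $c(j)$ be the label of the inner point at angle $\psi+20\dg j$. On these $18$ points, let $H$ be the weight of six steps of $60\dg$, let $N$ be that of nine steps of $80\dg$, and let $M$ be that of three steps of $80\dg$ followed by four of $-60\dg$. None of these depends on the starting point, and averaging over starting points gives $3M=N-2H$. As $M=\pm 3$ and $H \in \{0,\pm 6\}$, either $H=\pm 6$, or $H=0$ and $N=\pm 9$. If $H=6$, then $c(j+3)=c(j)+1$ for all $j$. If $N=-9$, then $c(j+4)=c(j)-1$, and so $c(j+2)=c(j+20)=c(j)+1$. In both cases, $c(j+m)=c(j)+1$ for some $m \in \{2,3\}$. Since $c(j+m+1) \neq c(j)$, each difference $c(j+1)-c(j)$ is $0$ or $1$. Therefore, up to an overall sign,
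\begin{equation} \label{eq:phase}
c(j) \equiv \left\lfloor \frac{j+\varphi(\psi)}{m} \right\rfloor \pmod 3
\end{equation}
for some $\varphi(\psi) \in \mathbb{Z}/3m\mathbb{Z}$.

We claim that $m$ and the sign do not depend on $\psi$. The map $\Sigma$ shows that $H$ and the weight of the heptagon starting at the inner point $\psi$ are unchanged when $2\alpha$ is added to $\psi$. Both are locally constant, and so they are constant. Now $H$ determines $m$, and it determines the sign if $m=3$. If $m=2$, the heptagon visits the inner points $j=0,5,10,15$. Under~\eqref{eq:phase}, their labels are $0,2,2,1$ or $0,0,2,2$ up to an additive constant, and in both cases the weight is $3$. The opposite sign gives weight $-3$. This proves the claim, so after renaming the labels we may assume~\eqref{eq:phase} for all generic $\psi$.

Suppose now that $\varphi$ is constant on the generic angles just before $\psi_0$. We will show that it keeps this value just after $\psi_0$. As $\varphi(\psi+20\dg)=\varphi(\psi)+1$, we may assume that the value is $0$. Put $c(j)=\lfloor j/m \rfloor$ and let $z_j$ be the inner point at angle $\psi_0+20\dg j$. A short arc ending at $z_j$ then lies in $L_{c(j)}$.

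Suppose that $z_j-x$ is inward for some $j \equiv 3 \pmod m$. Then $c(j-4)$, $c(j-3)$ and $c(j)$ are the three different labels. Let $k \in \{3,4\}$ and $r=|z_{j+k}-z_j|$. One of the given arcs in $L$, taken very close to $C_1(x)$, crosses $C_r(z_{j+k})$ transversally at a point $y$ near $z_j$. Since $|y-x|$ is slightly less than $1$, the law of cosines shows that the points of $C_1(x)$ at distances $1$ and $d$ from $y$ differ from $y$ in angle by slightly more than $60\dg$ and $80\dg$. So $y$ comes slightly before $z_j$, and it is at distances $1$ and $d$ from inner points slightly before $z_{j-3}$ and $z_{j-4}$. The points near $y$ therefore lie in neither $L_{c(j-3)}$ nor $L_{c(j-4)}$. Thus our arc lies in $L_{c(j)}$ near $y$, and so $z_{j+k} \notin L_{c(j)}$. By~\eqref{eq:phase}, this excludes the values $\varphi=1,2,3$ near $\psi_0$ if $m=2$, and the values $\varphi=5,6,7,8$ if $m=3$.

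Similarly, suppose that $z_j-x$ is outward for some $j \equiv -4 \pmod m$. An arc in $L$ just outside $C_1(x)$ crosses the circle about $z_{j-k}$ through $z_j$ at a point $y$ near $z_j$. The two angles are now slightly less than $60\dg$ and $80\dg$, so $y$ is at distances $1$ and $d$ from inner points slightly before $z_{j+3}$ and $z_{j+4}$. It follows that $z_{j-3},z_{j-4} \notin L_{c(j)}$. This excludes $\varphi=3,4,5$ if $m=2$, and $\varphi=1,2,3,4$ if $m=3$. So if both kinds of index $j$ exist, then $\varphi=0$ just after $\psi_0$.

At most six unit vectors are not regular, and $u$ is inward exactly when $-u$ is outward. So the inward and the outward vectors each contain an open arc of $60\dg$. If $m=2$, both kinds of index therefore always exist. Then $\varphi$ is constant, contradicting $\varphi(\psi+20\dg)=\varphi(\psi)+1$.

If $m=3$, the candidates of each kind form a regular hexagon, which contains an inward and an outward vector unless none of its six vectors is regular. So both kinds of index exist for all $\psi_0$ outside one class modulo $20\dg$, and $\varphi$ is constant on an open interval of length $20\dg$. Then $C_1(x)$ splits into six arcs of $60\dg$ lying in $L_0,L_1,L_2,L_0,L_1,L_2$ in turn. Measure angles from one of the division points. The outer point at angle $5\dg$ has inner neighbors at $-45\dg$, $55\dg$ and $5\dg+\alpha$, which are interior to three consecutive arcs. So this point is not in $L$, a contradiction.
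\end{proof}

\begin{lemma} \label{lem:conseq}
(a) If $L$ is a union of three closed sets, each contained in some $S_i$, then the set of $x$ with $R(x) \subset L$ has no accumulation point.

(b) No point has an $ij$-edge, a $jk$-edge and a $ki$-edge for distinct $i,j,k$.

(c) The set $Z$ is totally disconnected.
\end{lemma}

\begin{proof}
For (a), suppose that such points $x_n \neq x$ tend to $x$, with $(x_n-x)/|x_n-x| \to v$. Then $R(x) \subset L$, and the circles $C_1(x_n)$ contradict Lemma~\ref{lem:three} with $v_1=v_2=v_3=v$.

For (b), let $v_1,v_2,v_3$ be directions of the edges and let $L$ be the union of the other three colors. Any two of the edges involve all of $i,j,k$. By Lemma~\ref{lem:edge}(a), $L$ contains the points near $x+ru$ that are outside $C_r(x)$ if $u$ is outward, and those inside if $u$ is inward. So $R(x) \subset L$, and Lemma~\ref{lem:three} is again contradicted.

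For (c), a finite union of closed totally disconnected sets in the plane is totally disconnected, so otherwise some $S_i \cap S_j \cap S_k$ contains a continuum. By Lemma~\ref{lem:edge}(b), the other three colors cover the ring of each of its points. This contradicts (a).
\end{proof}

\subsection{Vertices}

We use two standard facts about a closed totally disconnected set $F$ in a disc $Q$. First, any loop in $Q$, and any path with its ends outside $F$, can be moved off $F$ by an arbitrarily small perturbation. Second, any $1$-cycle in $Q \setminus F$ is homologous modulo $2$ to a sum of arbitrarily small loops, each arbitrarily near a point of $F$ about which the cycle winds an odd number of times. (By Alexander duality, the homology class is determined by the winding numbers. The points of $F$ with odd winding number form a compact set which splits into small relatively open compact parts, and we surround each part separately.)

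Let $\gamma$ be a loop avoiding $Z$. Divide it into paths that each meet at most two of the $S_i$, and choose one color of each division point. This gives a closed walk on the colors. Let $\Lambda(\gamma)$ be the graph of pairs $ij$, with $i \neq j$, that the walk uses an odd number of times. All its degrees are even. The nerve of our cover of $\mathbb{E}^2 \setminus Z$ is a graph, and $\Lambda$ is the map induced on homology modulo $2$ by the canonical map to the nerve. So $\Lambda$ is additive and depends only on the homology class of $\gamma$ in $\mathbb{E}^2 \setminus Z$. If $ij \in \Lambda(\gamma)$, then $\gamma$ meets $S_i \cap S_j$.

Call $x$ an {\it $ij$-vertex} if each neighborhood of $x$ contains a loop $\gamma$ avoiding $Z$ with $ij \in \Lambda(\gamma)$. The $ij$-vertices form a closed set, and a {\it vertex} is an $ij$-vertex for some $ij$. For each $ij$-vertex $x$, some fixed cycle of colors through $ij$ lies in $\Lambda(\gamma)$ for loops $\gamma$ in arbitrarily small neighborhoods of $x$. We call it a {\it cycle of $x$}. Its colors are colors of $x$. If $kl$ is a pair in a cycle of $x$, then every neighborhood of $x$ contains a continuum in $S_k \cap S_l$, since otherwise the loops could be moved off $S_k \cap S_l$. By Lemma~\ref{lem:edge}(b),
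\begin{equation} \label{eq:ring}
\text{every point of } R(x) \text{ has a color other than } k \text{ and } l.
\end{equation}

The next lemma is our way of finding vertices.

\begin{lemma} \label{lem:pieces}
Let $Q$ be a closed topological disc, and partition each $S_i \cap Q$ into finitely many closed pieces. Let $\gamma$ and $\gamma'$ be paths in $Q$ with the same ends, where $\gamma$ avoids $Z$. Then there is a sequence of pieces, from one containing the start of $\gamma$ to one containing its end, with the following property. Any two consecutive pieces have different colors $i,j$ and meet on $\gamma$, and their intersection meets $\gamma'$ or contains an $ij$-vertex.
\end{lemma}

\begin{proof}
A path in $Q \setminus Z$ gives a walk on the pieces in the same way as above. The pairs used an odd number of times by $\gamma$ contain a path from its first piece to its last, and this is our sequence. Let $P,P'$ be consecutive pieces, of colors $i,j$, with $P \cap P'$ disjoint from $\gamma'$. Move $\gamma'$ off $Z$, keeping it disjoint from $P \cap P'$. The loop formed by $\gamma$ and $\gamma'$ uses the pair $PP'$ an odd number of times. Hence so do some arbitrarily small loops in $Q \setminus Z$. These loops meet $P \cap P'$. They also meet at most one piece of each color, so their graphs $\Lambda$ contain $ij$. A limit point of these loops is an $ij$-vertex in $P \cap P'$.
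\end{proof}

In applying this lemma, we use that each component of a compact set has arbitrarily close neighborhoods that are relatively open and closed. So we can choose each piece to lie arbitrarily close to a single component of $S_i \cap Q$.

\begin{lemma} \label{lem:exist}
(a) There is a vertex.

(b) If $x$ has colors $i$ and $j$, then the endpoints of every maximal arc of $R(x)$ in $S_i \cap S_j$ are $ij$-vertices.
\end{lemma}

\begin{proof}
By admissibility, a connected subset of $S_i$ has diameter at most $1$. For (a), let $\gamma$ and $\gamma'$ closely follow the two halves of a circle of radius $100$ in a larger disc $Q$, and take pieces of diameter less than $2$. Two consecutive pieces given by Lemma~\ref{lem:pieces} meet near the middle of $\gamma$. Their intersection misses $\gamma'$, so it contains a vertex.

For (b), suppose that the arc lies on $C_r(x)$ and that its endpoint $y$ is not an $ij$-vertex. Take a small rectangle $Q$ around $y$, in polar coordinates about $x$, that contains no $ij$-vertex. Let it extend from radius $r-2\delta$ to $r+2\delta$. Choose one radial side $\gamma$ through a point of the arc that is not in $Z$, and the other through a point of $C_r(x)$ that is not in $S_i \cap S_j$. For small $\delta$, the side $\gamma$ meets only the colors $i$ and $j$, and the opposite side misses $S_i \cap S_j$. Let $\gamma'$ be the rest of the boundary of $Q$.

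No component of $S_i \cap Q$ or $S_j \cap Q$ crosses $C_r(x)$. So we may choose each piece of these colors to lie entirely below radius $r+\delta$ or entirely above radius $r-\delta$. The sequence from Lemma~\ref{lem:pieces} has consecutive pieces of these two kinds. Their intersection misses $\gamma'$, so it contains an $ij$-vertex, a contradiction.
\end{proof}

Suppose that $x$ is a vertex with the cycle $1234$. Let $A=A(x)$ be the closure of the union of all arcs of $R(x)$ in $S_1 \cap S_3$, and define $B=B(x)$ in the same way from $S_2 \cap S_4$. By~\eqref{eq:ring}, the ring is covered by $S_5$, $S_6$, $S_1 \cap S_3$ and $S_2 \cap S_4$. Since $S_5 \cup S_6$ is closed, it follows that
\begin{equation} \label{eq:AB}
R(x) \subset A \cup B \cup S_5 \cup S_6.
\end{equation}
By Lemma~\ref{lem:two}, there is an arc of $A$ or $B$ on $C_d(x)$ and in each arc of $C_1(x)$ longer than $120\dg$.

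\begin{lemma} \label{lem:isolated}
A vertex $x$ with at most four colors is isolated among the vertices. Every cycle of $x$ has length four, and $x$ has an edge for each pair in such a cycle.
\end{lemma}

\begin{proof}
Suppose that distinct vertices $x_n$ tend to $x$. We may assume that they have a common cycle, which uses only colors of $x$. If it is a triangle, then~\eqref{eq:ring} and Lemma~\ref{lem:conseq}(c) show that the other three colors cover each $R(x_n)$. This contradicts Lemma~\ref{lem:conseq}(a). So we may assume that the cycle is $1234$. By Lemma~\ref{lem:conseq}(a) and~\eqref{eq:AB}, both $A(x_n)$ and $B(x_n)$ are nonempty for large $n$.

There are points $a_n$ and $b_n$, interior to arcs of $A(x_n)$ and $B(x_n)$, such that the lines $x_na_n$ and $x_nb_n$ make an angle of at least $10\dg$. Otherwise, all these arcs would lie within $20\dg$ of one line through $x_n$, leaving a gap of $140\dg$. Pass to a subsequence along which $a_n$ and $b_n$ converge, and take large $n \neq m$. The circle about $a_n$ through $x_n$ and the circle about $b_m$ through $x_m$ meet at a point $z$ near $x$. By moving $a_n$ and $b_m$ slightly along their arcs, we can ensure that $z \neq x_n,x_m$. Then the arc through $a_n$ crosses the circle about $z$ through $a_n$, and likewise for $b_m$. So $z$ has none of the colors $1,2,3,4$. But these are the only colors near $x$. This contradiction shows that $x$ is isolated.

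In a small disc about $x$, it now follows that $\Lambda(\gamma)$ depends only on the parity of the winding number of $\gamma$ about $x$. So if $ij$ is in a cycle of $x$, then every small loop that avoids $Z$ and winds once around $x$ meets $S_i \cap S_j$. If $\{x\}$ were a component of $S_i \cap S_j$, there would be such a loop missing $S_i \cap S_j$. Hence $x$ has an $ij$-edge. By Lemma~\ref{lem:conseq}(b), the cycle is not a triangle.
\end{proof}

\subsection{Vertices with four colors}

Suppose that $x$ is a vertex with four colors and cycle $1234$. Fix edges $\Gamma_{12},\Gamma_{23},\Gamma_{34},\Gamma_{41}$ at $x$. Here, and at any other vertex with four colors, we choose each edge to lie on a circle whenever this is possible. A point $q \in R(x)$ is a {\it center for $x$} if one of these edges lies on the circle about $q$ through $x$. Each edge has at most one center, so there are at most four centers for $x$. Everything we prove about $A$ holds equally for $B$.

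\begin{lemma} \label{lem:local}
Let $q \in C_r(x)$.

(a) Suppose that $q$ has all four colors of $x$ and is the center of at most one edge at $x$. Then the points near $q$ on one side of $C_r(x)$ have none of these colors. In particular, $q \notin A \cup B$.

(b) Suppose that $q \in A$ is not a center for $x$. Then $\Gamma_{41} \cup \Gamma_{12}$ and $\Gamma_{23} \cup \Gamma_{34}$ lie on opposite closed sides of $C_r(q)$, and $q$ has neither color $2$ nor color $4$.
\end{lemma}

\begin{proof}
Two edges that share a color of $q$ lie on the same closed side of $C_r(q)$. In (a), there are three consecutive edges that do not lie on this circle, so they all have points strictly on the same side. They involve all four colors, and we apply Lemma~\ref{lem:edge}(a). The ring near $q$ then lies in $S_5 \cup S_6$, so an arc of $A$ or $B$ near $q$ would lie in $Z$.

In (b), the same argument shows that the four edges do not all lie on one side. So the two unions lie on opposite sides, and both $\Gamma_{12} \cup \Gamma_{23}$ and $\Gamma_{34} \cup \Gamma_{41}$ cross $C_r(q)$.
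\end{proof}

An {\it end} of $A$ is a point of $A$ that is not interior to an arc of $A$. Every end is an endpoint of a maximal arc or a limit of such endpoints, so it is a $13$-vertex by Lemma~\ref{lem:exist}(b).

Let $y$ be an end of $A$ that is not a center for $x$. By Lemmas~\ref{lem:local}(b) and~\ref{lem:isolated}, it is an isolated vertex whose colors are exactly $1,3,5,6$. It has a cycle containing the pair $13$, and so also the pair $56$. Being isolated, $y$ is an endpoint of an arc of $A$, which we take as its $13$-edge. The center of this edge is $x$, so at most three neighbors of $y$ in $R(x)$ are centers for $y$. Call a neighbor of $y$ {\it bad} if it is not in $B$ or if it is the center of the $56$-edge at $y$.

\begin{lemma} \label{lem:bad}
Such a point $y$ has at most three bad neighbors. If it has three, then two of them lie in $A$ and are centers for $x$.
\end{lemma}

\begin{proof}
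Let $q$ be a neighbor at distance $r$ that is not the center of the $56$-edge. Then this edge has a point strictly on one side of $C_r(q)$. By Lemma~\ref{lem:edge}(a), the colors $5$ and $6$ are missing from an open arc of $R(x)$ with endpoint $q$. So $q \in A \cup B$ by~\eqref{eq:AB}. Suppose further that $q$ is not a center for $y$. Then either a second edge at $y$ has a point strictly on that same side, or the three other edges all have points strictly on the opposite side. In both cases, the colors $5$, $6$ and one of $1,3$ are missing from such an arc, so $q \in B$. Thus every bad neighbor is a center for $y$, and there are at most three.

If there are three, then each is the center of exactly one edge at $y$. Let $q$ be either of the two that are not the center of the $56$-edge. Then $q \in A$, and $q$ is an end of $A$ because $y$ has color $1$. If $q$ were not a center for $x$, its colors would be exactly $1,3,5,6$. Lemma~\ref{lem:local}(a), applied at $y$, would then give points near $q$ with no color.
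\end{proof}

We will contradict this lemma by counting. Note first that $A$ and $B$ are both nonempty. If $B$ were empty, then $A$ would have at least two maximal arcs on $C_1(x)$ and one on $C_d(x)$. One of their six endpoints would not be a center for $x$, and it would have eight bad neighbors.

Choose a direction $v_{ij}$ of each edge $\Gamma_{ij}$. Let $I_A$ be the set of unit vectors $u$ with
$$\langle u,v_{41} \rangle,\ \langle u,v_{12} \rangle \ \geq\ 0\ \geq\ \langle u,v_{23} \rangle,\ \langle u,v_{34} \rangle,$$
and define $I_B$ by shifting the colors cyclically by one. By Lemma~\ref{lem:local}(b), $A$ lies in the four sets $x \pm rI_A$, which we call {\it $A$-cells}, and $B$ lies in the four {\it $B$-cells} $x \pm rI_B$. The sets $\pm I_A,\pm I_B$ are therefore arcs. Their interiors have four different strict sign patterns, so these interiors are disjoint. Hence each arc is shorter than $180\dg$ and the two types alternate around the circle. If $q$ is a center for $x$, then $q-x$ is orthogonal to some $v_{ij}$, so $q$ is not interior to any cell.

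An $A$-cell is {\it empty} if it misses $A$. Otherwise, its {\it first} and {\it last} points are the first and last points of $A$ in it, and these are ends of $A$. We use the same words for $B$. A point is first in at most one cell and last in at most one cell. If it is both, then it lies in $A \cap B$, so it is the center of two edges at $x$ by Lemma~\ref{lem:local}(a). Hence centers for $x$ occur at most four times in total as first or last points. After reversing the orientation if necessary, we may assume that $p \leq 2$, where $p$ is the number of cells whose last point is a center for $x$. Call the remaining nonempty cells {\it ordinary}, and give the same name to their last points.

Let $y$ be an ordinary last point of $A$. Its eight neighbors are assigned in pairs to the four $B$-cells, according to their circle and whether they come before or after $y$. Since neighbors differ in angle by at most $80\dg$, a neighbor can lie in $B$ only if it lies in its assigned cell.

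\begin{lemma} \label{lem:count}
(a) At most $p$ ordinary last points have three bad neighbors.

(b) Let $y$ and $y'$ be the last points of an ordinary $A$-cell and an ordinary $B$-cell. Consider the two neighbors of $y$ assigned to the cell of $y'$ and the two neighbors of $y'$ assigned to the cell of $y$. At least two of these four are bad.
\end{lemma}

\begin{proof}
For (a), suppose that $y$ has three bad neighbors and lies in $x+rI_A$, say. Two of them lie in $A$ and are centers for $x$. If one of these had its angle in $-I_A$, then $I_A$ would extend at least $100\dg$ from $y$ on the other side. All four neighbors on that side would then be bad, which is impossible. So the angles of these two neighbors are the two endpoints of $I_A$. One of them comes after $y$, so it is the last point of the cell with the same angles on the other circle. This associates with $y$ one of the $p$ exceptional cells, and different points $y$ give different cells.

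For (b), assume by symmetry that the cell of $y'$ follows that of $y$, and let $\theta_0$ be the angle from $y$ to $y'$. Let $\theta$ be either of the two angles between neighbors on their circles. We show that the neighbor of $y$ at angle $+\theta$ or the neighbor of $y'$ at angle $-\theta$ is bad. If $\theta>\theta_0$, the former comes after $y'$, so it is not in $B$. If $\theta<\theta_0$, the latter comes after $y$, so it is not in $A$.

Suppose that $\theta=\theta_0$, so that $|y-y'|=r \in \{1,d\}$. Let $\Gamma$ and $\Gamma'$ be the $56$-edges at $y$ and $y'$. The points of the ring just after $y'$ lie in $S_5 \cup S_6$ and outside $C_r(y)$. By Lemma~\ref{lem:edge}(a), $\Gamma$ has no point inside $C_r(y')$. Likewise, the points just after $y$ lie in $S_5 \cup S_6$ and inside $C_r(y')$, so $\Gamma'$ has no point outside $C_r(y)$. If $y'$ is the center of $\Gamma$, we are done. Otherwise, $\Gamma$ has a point outside $C_r(y')$, so the colors $5$ and $6$ are missing near $y'$ inside $C_r(y)$. Then the part of $\Gamma'$ near $y'$ lies on $C_r(y)$. By our choice of edges, $\Gamma'$ lies on a circle, which must be $C_r(y)$. So $y$ is a bad neighbor of $y'$.
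\end{proof}

At least two inner cells and one outer cell are nonempty, so there is an ordinary cell. Its last point has two bad neighbors for each empty cell of the other type, so at most one cell of that type is empty. That type therefore also has an ordinary cell, and the same argument applies again. So the numbers $e_A$ and $e_B$ of empty cells of the two types are both at most $1$.

Write $p=p_A+p_B$ according to type, and count the bad neighbors of all ordinary last points. Each pair of an $A$-cell and a $B$-cell contributes at least two, unless one of them is among the $p$ exceptional cells or both are empty. By Lemmas~\ref{lem:bad} and~\ref{lem:count},
$$2(4-p_A)(4-p_B)-2e_Ae_B \ \leq\ 2(8-p-e_A-e_B)+p.$$
Hence $2(4-p_A)(4-p_B) \leq 16-p$. But the left-hand side is at least $24$ if $p \leq 1$ and at least $16$ if $p=2$. This contradiction, together with Lemma~\ref{lem:isolated}, shows that every vertex has at least five colors.

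\subsection{Vertices with five or six colors}

By Lemma~\ref{lem:exist}(a), there is a vertex $x$, and we may assume that it has the colors $1,\dots,5$. Call a point $z \in R(x)$ {\it plain} if it is not in $Z \cup S_6$. No point of $R(x)$ is interior to any of $S_1,\dots,S_5$. So a plain point $z$ has exactly two colors $i,j$, and it is interior to an arc of $R(x)$ in $S_i \cap S_j$. By Lemma~\ref{lem:exist}(b), this arc continues until it reaches a vertex. Let $f(z)>0$ be the angle from $z$ to the next vertex on its circle.

Plain neighbors $z$ and $z'$ satisfy $f(z)=f(z')$. Indeed, if $f(z')<f(z)$, then the next vertex after $z'$ is a neighbor of an interior point of the arc through $z$. It therefore lacks the colors $i$ and $j$, although every vertex has at least five colors.

Choose a heptagon whose images under all powers of $\Sigma$ avoid $Z$ and the boundary of $S_6 \cap R(x)$ in $R(x)$. This is possible because both sets are nowhere dense in the ring. Join each point $z$ of these heptagons to $\Sigma z$. We obtain an infinite cylindrical grid of neighbors whose layers are heptagons, and no two adjacent points of the grid have color $6$. Call a link of the grid {\it plain} if both its ends are plain. Each point of color $6$ on a cycle spoils exactly two links of that cycle, and no link is spoiled twice. So each heptagon has an odd number of plain links. Each square of the grid has none, two consecutive ones, or all four.

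Consider the components of the graph of plain links. The plain links of a square belong to one component, so each component has an even number of links in every square. Summing over the seven squares between two consecutive layers, we see that the number of links of a component in a layer has the same parity for all layers. For some component this parity is odd, and so that component is infinite.

The function $f$ takes a constant value $f_0>0$ on this component. Two of its points lie on the same circle and differ in angle by less than $f_0$. The next vertex after the earlier one is then also the next vertex after the later one, so their values of $f$ differ. This contradiction completes the proof of Theorem~\ref{thm:closed}.

\section{Concluding remarks}

Our proof gives neither a value for $\varepsilon$ nor an explicit $7$-chromatic graph. It does show that one finite graph works for a continuum of ratios. Take a transcendental $d$ in the range of Theorem~\ref{thm:main}. By the De Bruijn--Erd\H{o}s theorem, there is a finite $7$-chromatic graph drawn in the plane with all edges of length $1$ or $d$. By the Tarski--Seidenberg theorem, the set of ratios for which this graph has such a drawing is semialgebraic over $\mathbb{Q}$. Since it contains a transcendental number, it contains an interval.

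We have not settled the Hadwiger--Nelson problem, nor have we shown that $\chi(\{1,d\})=7$ for all $1<d<\sqrt{7}/2$, though we expect this to be true. The obstacle is Lemma~\ref{lem:three}. For $1<d<2\sin 40\dg$, all angles between neighbors lie strictly between $40\dg$ and $80\dg$, so nine equal sectors properly $3$-color a whole neighborhood of the ring. A vertex with three colors then cannot be ruled out by its ring alone. It would be natural to try to combine the methods of this paper with Voronov's argument~\cite{Vo} for intervals of distances.

\end{document}
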